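\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\fh{\mathfrak{h}}
\def\calM{\mathcal{M}}
\def\calP{\mathcal{P}}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\e{\epsilon}
\def\g{\gamma}
\def\k{\kappa}
\def\s{\sigma}
\def\p{\partial}
\def\ti{\tilde}
\def\li{\langle}
\def\ri{\rangle}
\def\rd{\,{\rm d}}
\def\osc{\operatorname{osc}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title[Brownian curves]{Central Affine Curve Flows with Brownian Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
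\maketitle

\section{Introduction}

A curve $\g:\R\to\R^n\setminus\{0\}$ is parametrized by central affine arc-length if $\det(\g,\g_x,\ldots,\g_x^{(n-1)})=1$. Let $\calM_n(\R)$ be the space of these curves. Each of them satisfies an equation
$$\g_x^{(n)}=u_1\g+\cdots+u_{n-1}\g_x^{(n-2)},$$
and the {\it central affine curvatures\/} $u_i$ determine it up to $SL(n,\R)$. Terng and Wu \cite{TW} constructed commuting flows on $\calM_n(\R)$ under which the curvatures evolve by the Gelfand--Dickey hierarchy (see \cite{Pi} for $n=2$ and \cite{CIM} for $n=3$). After translation in $x$, the first of these flows is
\begin{align}
\g_t&=\g_{xx}-\tfrac2n u_{n-1}\g &&(n\geq3),\label{cf}\\
\g_t&=\tfrac14(u_1)_x\g-\tfrac12u_1\g_x &&(n=2).\label{pf}
\end{align}
They also constructed Hamiltonian structures and B\"acklund transformations (BTs), and reduced the Cauchy problem for a curve to the one for its curvatures. In this paper we solve the Cauchy problem for almost every curve with respect to the Gibbs measure of the first Hamiltonian $H_1=\oint u_{n-1}\rd x$, and we prove that this measure is invariant. We work modulo $SL(n,\R)$ throughout.

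Let $\fh=\{a\in\R^n\mid\sum a_i=0\}$. We read indices modulo $n$ and write $(Sa)_i=a_{i+1}$. Given $\phi:\R\to\fh$, set
$$v=\phi_x,\quad \a_i=\phi_{i+1}-\phi_i,\quad \b_i=\phi_i+\phi_{i+1},\quad w_i=e^{\a_i},$$
$$\g_\phi=e^{\phi_1}\Big(1,\ \textstyle\int w_1,\ \int w_1\int w_2,\ \ldots,\ \int w_1\cdots\int w_{n-1}\Big)^t.$$
If $\phi$ is smooth, then $\g_\phi$ lies in $\calM_n(\R)$, is annihilated by the operator $L=(\p_x-v_n)\cdots(\p_x-v_1)$, and has
$$u_{n-1}=\tfrac12|v|^2+\textstyle\sum_i(n-i)(v_i)_x .$$
So $v$ is the Miura variable. In this variable the second Poisson structure is $\p_x$ up to sign \cite{KW}, and $H_1=\frac12\oint|v|^2\rd x$. Hence the Gibbs measure of $H_1$ is white noise.

Fix $\s>0$, and let $I=\R$ or $I=S^1=\R/\Z$. Let $X=C(I,\fh)$, and let $\Omega$ be $X$ modulo constants. Let $\mu$ be the law on $\Omega$ of Brownian motion in $\fh$ with covariance $\s^2{\rm Id}$ if $I=\R$, and of the corresponding Brownian loop if $I=S^1$. We say that a random $\phi\in X$ has law $\mu$ if its class in $\Omega$ does. For such $\phi$, the field $v$ does not belong to the scaling critical space $H^{-1/2}_{\rm loc}$. The curvature $u_{n-1}$ is not a distribution, even after an infinite constant is subtracted. Nevertheless both flows have a meaning.

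For $n\geq3$, the flow \eqref{cf} is induced by the modified Gelfand--Dickey system
\beq\label{mgd}
\phi_t=K\phi_{xx}+Q(\phi_x),\qquad K=(S-1)^{-1}(S+1),\quad Q_i(v)=v_i^2-\tfrac1n|v|^2 .
\eeq
This system is equivalent to
\beq\label{wk}
(w_i)_t=(J_i)_x,\qquad J_i=w_i(\b_i)_x .
\eeq
Under $\mu$, the current $J_i$ is the derivative of the stochastic integral $\int w_i\rd\b_i$.

For $n=2$ we take $I=S^1$ and write $v=(\phi_1)_x$ and $w=w_1$. The flow \eqref{pf} is induced by the defocusing mKdV equation $v_t=\frac14v_{xxx}-\frac32v^2v_x$. Fix the constant in $\phi$ by $\oint w\rd x=1$, and let $y(x)$ be the primitive of $w$ with $\int_0^1(y-x)\rd x=0$. Regarding $w$ as a function of $y$ identifies $\Omega$ with the space of positive $w\in C(S^1)$ such that $\oint w^{-1}\rd y=1$. For $n=2$ we let $X$ denote this space. After a translation in $x$ that depends on time, mKdV becomes the renormalized equation
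\beq\label{mkdv}
v_t=\tfrac14v_{xxx}-\tfrac32\Big(v^2-\oint v^2w\rd x\Big)v_x .
\eeq
In the variable $y$ this is the Harry Dym equation
\beq\label{dym}
(w^{-2})_t=-\tfrac12w_{yyy},
\eeq
which makes sense for all positive continuous $w$.

\begin{defn}\label{reg}
A random continuous path $t\mapsto\phi(t)\in X$ is a {\it regular solution\/} if
\begin{enumerate}
\item[(i)] on each bounded time interval there is a constant $C$ such that the law of $\phi(t)$ in $\Omega$ is at most $C\mu$,
\item[(ii)] almost surely, \eqref{wk} (if $n\geq3$) or \eqref{dym} (if $n=2$) holds in the sense of distributions.
\end{enumerate}
\end{defn}

Our main results are the following two theorems.

\begin{thm}\label{main} {\rm [Cauchy problem with Brownian initial data]}

\noindent Let $\s>0$. Suppose that $n\geq3$ and $I=\R$ or $S^1$, or that $n=2$ and $I=S^1$. Then there are measurable maps $\Phi_t:X\to X$, $t\in\R$, with the following properties.
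\begin{enumerate}
\item[(a)] If $\phi$ has law $\mu$, then $\Phi_t\phi$ is a regular solution on $\R$ with initial value $\phi$, and it has law $\mu$ for every $t$. For $n\geq3$ it is locally H\"older continuous of every order less than $\frac12$ in $x$ and less than $\frac14$ in $t$.
\item[(b)] Every regular solution satisfies $\phi(t)=\Phi_{t-s}\phi(s)$ almost surely. In particular, $\Phi_{t+s}=\Phi_t\Phi_s$ almost everywhere.
\item[(c)] For $t\geq0$, $\Phi_{-t}$ is the limit in probability, as $\k\to\infty$, of the iterated BTs $T_\k^{\lfloor t/h\rfloor}$ of Theorem \ref{exp}.
\end{enumerate}
\end{thm}

\begin{thm}\label{app} {\rm [Approximation]} Let $I=S^1$.
\begin{enumerate}
\item[(a)] Let $n\geq3$, let $\phi$ have law $\mu$, and let $P_N$ be the projection onto frequencies at most $N$. Then the solution of
\beq\label{gal}
\phi^N_t=K\phi^N_{xx}+P_NQ(\phi^N_x),\qquad \phi^N(0)=P_N\phi,
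\eeq
converges to $\Phi_t\phi$ in probability, locally uniformly in $(x,t)$.
\item[(b)] Let $n=2$. Let $\mu_k$ be probability measures on $\{\phi\in\Omega\mid v\in L^2\}$ that are invariant under translations and under the mKdV flow of \cite{KT}. Suppose that $\mu_k\to\mu$ weakly, and that $\sup_k\int e^{p[\phi]}\rd\mu_k<\infty$ for every $p$, where $[\phi]$ is the H\"older seminorm of order $\frac13$. Then the solutions of \eqref{mkdv} with initial law $\mu_k$ converge in law, in $C(\R,X)$, to the regular solution with initial law $\mu$.
\end{enumerate}
\end{thm}

\begin{eg}
For $n=2$, Theorem \ref{main} says that mean zero white noise on the circle is invariant under the renormalized defocusing mKdV equation. The motivating example for Theorem \ref{app}(b) is the family of Gibbs measures with formal density $\exp(-\oint(\s^{-2}v^2+\theta(v_x^2+v^4))\rd x)$, as $\theta\to0$ (cf. \cite{Bo}, \cite{OQV}).

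For $n=3$, write $v_j=2\,{\rm Re}(\zeta e^{2\pi{\rm i}j/3})$. Then \eqref{mgd} gives the modified Boussinesq equation $\zeta_t=-\frac{\rm i}{\sqrt3}\zeta_{xx}+(\bar\zeta^2)_x$, which was solved in $L^2$ in \cite{Gr}. Theorem \ref{main} says that it preserves complex white noise, both on the circle and on the line.
\end{eg}

White noise is known to be invariant under KdV on the circle \cite{QV}, \cite{Oh} and on the line \cite{KMV}. There it lies above the threshold $H^{-1}$ of the deterministic theory. For mKdV it lies below the critical regularity. It also lies outside all the Fourier--Lebesgue spaces $\mathcal F\ell^p$, $p<\infty$, in which the renormalized equation was solved locally in time in \cite{KM}. Oh, Quastel and Valk\'o \cite{OQV} showed that white noise is a weak limit of invariant measures for mKdV, and left open the construction of the dynamics. We know of no earlier construction, either for mKdV or for the systems \eqref{mgd}.

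Several ideas come from earlier work. Approximation by commuting flows is due to Killip and Vi\c san \cite{KV}, and it was combined with an invariant measure in \cite{KMV}. We use commuting BTs in place of flows, together with an estimate of Chernoff \cite{Ch}. The invariance of $\mu$ under a BT is a Burke property in the sense of O'Connell and Yor \cite{OY}; see \cite{CS} and \cite{CGS} for discrete and periodic relatives. Our uniqueness class is modelled on \cite{DL} and \cite{AF}, and the commutator estimate for $n=2$ on \cite{CET}. The relation between mKdV and \eqref{dym} is classical \cite{Ka}. We do not treat closed curves or the higher flows, and we do not prove that solutions with mollified initial data converge.

This paper is organized as follows. Section \ref{s2} derives the weak forms \eqref{wk} and \eqref{dym}. Section \ref{s3} extends BTs to Brownian curves, and proves that they commute and preserve $\mu$. Section \ref{s4} shows that a BT with large parameter is a short time step of the flow. Theorem \ref{main} is proved in section \ref{s5}, and Theorem \ref{app} in section \ref{s6}.

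\section{Weak forms of the curve flows}\label{s2}

In this section, we
\begin{enumerate}
\item[(i)] relate \eqref{wk} and \eqref{dym} to the curve flows,
\item[(ii)] define $J_i$ for Brownian curves and prove a commutator lemma.
\end{enumerate}

Let $n\geq3$ and $\k>0$. Given any functions $w_i,J_i$ of $(x,t)$, set
$$U=\k\sum_i w_ie_{i,i+1},\qquad V=\k\sum_iJ_ie_{i,i+1}+U^2 .$$
If $(w_i)_t=(J_i)_x$, then
\beq\label{zc}
\begin{gathered}
U_t-V_x+[U,V]=-\k^2\sum_iE_ie_{i,i+2},\\
E_i=w_{i+1}J_i-w_iJ_{i+1}+(w_iw_{i+1})_x .
\end{gathered}
\eeq
When $w_i=e^{\a_i}$ and $J_i=w_i(\b_i)_x$, we have $E_i=0$, because $\b_{i+1}-\b_i=\a_i+\a_{i+1}$.

\begin{prop}
Let $n\geq3$ and let $\phi(x,t)$ be smooth. Then \eqref{mgd} and \eqref{wk} are equivalent. If they hold, the constants of integration in $\g_\phi$ can be chosen so that $\g_\phi$ solves \eqref{cf}.
\end{prop}

\begin{proof}
Equation \eqref{wk} reads $(\a_i)_t=(\b_i)_{xx}+v_{i+1}^2-v_i^2$. This is the result of applying $S-1$ to \eqref{mgd}, and $S-1$ is invertible on $\fh$.

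Now take $\k=1$, and replace $w_n$ and $J_n$ by $0$ in $U$ and $V$. The right side of \eqref{zc} still vanishes. So there is an upper unipotent matrix $Y$ with $Y_x=UY$ and $Y_t=VY$. Its rows satisfy
$$(Y_1)_t=J_1Y_2+w_1w_2Y_3=(Y_1)_{xx}+2v_1(Y_1)_x .$$
Hence $\g=e^{\phi_1}Y_1^t$ satisfies $\g_t=\g_{xx}+c\g$ for a scalar function $c$. Differentiating $\det(\g,\ldots,\g_x^{(n-1)})=1$ in $t$ gives $c=-\frac2nu_{n-1}$.
\end{proof}

\begin{prop}
Let $n=2$. For smooth periodic $\phi$, equation \eqref{mkdv} is equivalent to \eqref{dym}, and it is induced by \eqref{pf} up to a translation in $x$.
\end{prop}

\begin{proof}
Write $\g=w^{-1/2}(1,y)^t$ with $y_x=w$, and $u=u_1=v_x+v^2$. Then \eqref{pf} is equivalent to $y_t=-\frac12uw$, and this gives the mKdV equation for $v$. To preserve the condition $\int_0^1(y-x)\rd x=0$ we must translate with speed $\frac12\oint uw\rd x=\frac32\oint v^2w\rd x$. This gives \eqref{mkdv}, and it does not change $w$ as a function of $y$.

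Given $f\in C^\infty(S^1)$, the function $q=f(y)/w$ satisfies
$$q_{xxx}-4uq_x-2u_xq=f'''(y)w^2 .$$
So
$$\frac{\rd}{\rd t}\oint f(y)w^{-1}\rd x=2\oint\frac{y_tq_x}{w}\rd x=-\oint uq_x\rd x=\frac12\oint f'''(y)w^2\rd x .$$
Since $\rd y=w\rd x$, this is \eqref{dym}. The converse follows because the change of variables is invertible.
\end{proof}

We write $\li F,f\ri=\int Ff\rd x$, and $\|\cdot\|_p$ for the norm of $L^p(\mu)$. For $n\geq3$, norms of quantities that depend on the constant in $\phi$ are taken with $\phi(0)=0$. Unless stated otherwise, $O(\cdot)$ refers to every $L^p(\mu)$ with $p<\infty$. On an interval of length at most $\frac12$, the increments of a Brownian loop have a bounded density with respect to those of Brownian motion. So local estimates pass from $I=\R$ to $I=S^1$.

Let $n\geq3$. We define $\int_0^xJ_i$ to be the locally uniform limit of the left Riemann sums for $\int_0^xw_i\rd\b_i$ along dyadic partitions. It exists $\mu$-almost surely and equals the It\^o integral. The processes $\a_i$ and $\b_i$ are independent, so it also equals the Stratonovich integral. Let $F^\e$ denote the convolution of $F$ with a smooth probability density $\chi_\e(x)=\e^{-1}\chi(x/\e)$, where $\chi$ is supported in $[-1,1]$.

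\begin{lem}\label{comm}
Let $E_i^{(\e)}$ be the expression $E_i$ of \eqref{zc} formed from $w^\e$ and $J^\e$. Then $\sup_{0\leq x\leq1}|\int_0^xE_i^{(\e)}|\to0$ in every $L^p(\mu)$ as $\e\to0$.
\end{lem}

\begin{proof}
We use the Wong--Zakai argument. Let $F,G$ be It\^o processes whose coefficients have all moments. Then $\int_0^xF^\e\rd G^\e$ is the average of $\int_0^xF(z-a)\rd G(z-b)$ over independent shifts $a,b$ with density $\chi_\e$. For $a>b$ this is an It\^o integral. For $a<b$ it is a boundary term minus the It\^o integral $\int_0^xG(z-b)\rd F(z-a)$.

By the Burkholder--Davis--Gundy inequality these converge, uniformly in $x$ and in $L^p$, to $\int F\rd G$ and to $\int F\rd G+[F,G]$ respectively. Each case has probability $\frac12$, so the limit is the Stratonovich integral. Hence $\int_0^xE_i^{(\e)}$ tends to
$$\int_0^xw_iw_{i+1}\circ{\rm d}(\b_i-\b_{i+1})+w_iw_{i+1}\Big|_0^x ,$$
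which vanishes by the chain rule.
\end{proof}

\section{B\"acklund transformations}\label{s3}

In this section, we define BTs for continuous $\phi$, prove a permutability formula, and prove that BTs preserve $\mu$. Here $n\geq2$.

Let $\k\geq1$, and let the $w_i$ be positive continuous functions. Consider the system
\beq\label{lin}
(\psi_i)_x=\k w_i\psi_{i+1}.
\eeq
Given a positive solution, set
$$s_i=\frac{\psi_i}{\k\psi_{i+1}},\qquad r_i=\frac{w_i}{s_i}=\k e^{\eta_i},\qquad R={\rm diag}(r_1,\ldots,r_n).$$
We call $w$ {\it $M$-regular\/} on an interval if, on each subinterval of length at most $1/\k$, there is a constant $c\in\R^n$ with $|\log w_i-c_{i+1}+c_i|\leq M$ for all $i$. For $\xi\in\R^n$, let $\osc\xi=\max\xi_i-\min\xi_i$.

\begin{lem}\label{con}
Let $w$ be $M$-regular on $[a,b]$, and let $\psi$ be a positive solution of \eqref{lin}. There is a constant $C=C(n)$ such that the following hold.
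\begin{enumerate}
\item[(i)] $|\eta(x)|\leq C(1+M)$ for $x\geq a+1/\k$, and $|\eta(x)|\leq C(1+M+|\eta(a)|)$ for all $x\in[a,b]$.
\item[(ii)] If $z$ is any solution of \eqref{lin}, then $\xi=(z_i/\psi_i)$ satisfies $\xi_x=R(S-1)\xi$. For $x'\leq x$, the solution operator $P(x,x')$ of this equation is a stochastic matrix, and it contracts $\osc\xi$ by the factor
$$\Theta(x,x')=\exp\big(-\lfloor\k(x-x')\rfloor e^{-C(1+M)}\big).$$
\item[(iii)] If $z$ is positive, then $\osc(\log(z_i/\psi_i))$ contracts by the same factor.
\end{enumerate}
\end{lem}

\begin{proof}
On an interval of length $e^{-M}/\k$, replace $\psi_i$ by $e^{c_i}\psi_i$. The new weights lie in $[e^{-M},e^M]$. So all entries of the transfer matrix lie between $e^{-2nM}/n!$ and $e$. On a shorter interval the diagonal entries are at least $1$ and all entries are at most $e$. This gives (i).

The equation in (ii) is a direct computation. Over such an interval, every row of $P$ dominates $e^{-2nM}/(e\,n!)$ times one fixed probability vector. This gives the contraction. To get (iii), join the logarithms of the two initial values by a segment, and apply (ii) to the derivative along the segment.
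\end{proof}

Now let $w_i=e^{\a_i}$, so that $\eta\in\fh$. Suppose that, for each $l>0$, the oscillation of $\phi$ on $[x,x+l]$ stays bounded along some sequence $x\to-\infty$. This holds if $\phi$ has periodic increments, and it holds $\mu$-almost surely. By Lemma \ref{con}, \eqref{lin} then has a positive solution on $\R$ that is unique up to a factor. Up to normalization, it is the limit of the solutions with arbitrary positive data at a point $a\to-\infty$. We use this solution to define
$$B_\k\phi=\ti\phi=\phi+\eta .$$
By Lemma \ref{con}(i), $\ti\phi$ satisfies the same hypothesis as $\phi$. The map $B_\k$ commutes with translations and with the addition of constants, and it preserves periodicity. From \eqref{lin} we get
\begin{gather}
\ti w_i=w_{i+1}\frac{s_i}{s_{i+1}}=w_i-(s_i)_x,\qquad \rd\ti\phi_i=\rd\phi_{i+1}+(r_{i+1}-r_i)\rd x,\label{bt}\\
\rd\eta=\rd\a+\k b^+(\eta)\rd x,\qquad b_i^\pm(\eta)=e^{\eta_{i\pm1}}-e^{\eta_i}.\label{sde}
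\end{gather}
For smooth $\phi$, this is the Darboux transformation of $L$ with respect to its eigenfunction $e^{\phi_1}\psi_1$ with eigenvalue $\k^n$. So it is a BT of the kind studied in \cite{TW}.

\begin{thm}\label{perm} {\rm [Permutability]}
Let $\k<\bar\k$. Let $s$ and $\bar s$ be the ratios of $\phi$ with parameters $\k$ and $\bar\k$, and let $\hat s$ be the ratios of $B_\k\phi$ with parameter $\bar\k$. Then
\beq\label{pm}
s_i+\hat s_i=\frac{\bar s_i\bar s_{i+1}-s_is_{i+1}}{\bar s_{i+1}-s_{i+1}} .
\eeq
The same formula holds with $\k$ and $\bar\k$ exchanged. Consequently $B_\k B_{\bar\k}=B_{\bar\k}B_\k$.
\end{thm}

\begin{proof}
Let $z$ be a positive solution with parameter $\bar\k$, and set
$$\hat z_i=\bar\k^{-1}z_i-s_iz_{i+1}=z_{i+1}(\bar s_i-s_i).$$
By \eqref{bt}, $(\hat z_i)_x=\bar\k\ti w_i\hat z_{i+1}$. If $\psi$ and $z$ both start from $(1,\ldots,1)$ at a point $a$, then $\hat z$ is negative at $a$, and so it stays negative. Letting $a\to-\infty$ gives $\bar s_i\leq s_i$ for the solutions defined on $\R$.

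For these solutions $\hat z$ is nowhere the zero vector, because $\prod s_i=\k^{-n}\neq\prod\bar s_i$. Transfer matrices have positive entries, so $-\hat z$ is a positive solution on $\R$ for $B_\k\phi$. Hence
$$\hat s_i=\bar s_{i+1}\frac{\bar s_i-s_i}{\bar s_{i+1}-s_{i+1}},$$
which is \eqref{pm}. The same computation applies in the other order. The weights of $B_{\bar\k}B_\k\phi$ are $w_i-(s_i+\hat s_i)_x$, and the right side of \eqref{pm} is symmetric in $s$ and $\bar s$.
\end{proof}

\begin{thm}\label{inv} {\rm [Invariance of white noise under BTs]}
The map $B_\k$ preserves $\mu$, both for $I=\R$ and for $I=S^1$.
\end{thm}

\begin{proof}
{\it Step 1: a finite interval.} Let $\mathcal W$ be the Wiener measure on the increments of $\phi$ on $[0,1]$. Let $\nu$ be the probability density on $\fh$ proportional to $\exp(-\k\s^{-2}\sum e^{\eta_i})$. Given $a\in\fh$, solve \eqref{sde} with $\eta(0)=a$, and set $a'=\eta(1)$ and $\ti\phi=\phi+\eta$. The solution exists on all of $[0,1]$, since it comes from \eqref{lin}. Writing $\a^\flat_i=\ti\phi_i-\ti\phi_{i-1}$, we have
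\beq\label{back}
\rd\eta=\rd\a^\flat-\k b^-(\eta)\rd x .
\eeq
After the signs of $x$ and of the index are reversed, this has the form \eqref{sde}. So $(a,\phi)\mapsto(a',\ti\phi)$ is a bijection. We claim that it preserves $\nu\otimes\mathcal W$.

The process $\a$ has covariance $\s^2\Gamma$, where $\Gamma=2-S-S^{-1}$. We have
$$\s^2\Gamma\nabla\log\nu=\k(b^++b^-).$$
The vector field $b^+-b^-$ is divergence free on $\fh$ and annihilates $\sum e^{\eta_i}$. So the generators $\frac{\s^2}2\nabla\cdot\Gamma\nabla+\k b^\pm\cdot\nabla$ are adjoint to each other with respect to $\nu$. Both diffusions are nondegenerate on $\fh$, and neither explodes. Hence, if $a$ has law $\nu$, then $\eta$ is stationary, and $\eta(1-x)$ is the diffusion with drift $\k b^-$. By \eqref{back}, its driving noise is $\a^\flat(1-x)-\a^\flat(1)$. This is therefore a Brownian motion with covariance $\s^2\Gamma$, independent of $a'$. The claim follows.

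{\it Step 2: the line.} Step 1 applies to any interval. Start with law $\nu$ at a point that tends to $-\infty$, and use Lemma \ref{con}(iii). This proves the theorem for $I=\R$. It also shows that $\eta$ is adapted and that $\eta(x)$ has law $\nu$.

{\it Step 3: the circle.} By Lemma \ref{con}(iii), the map $a\mapsto a'$ at fixed $\phi$ is a strict contraction for the norm $\osc((S-1)^{-1}a)$. So $a\mapsto a'-a$ is a diffeomorphism of $\fh$. Its zero gives $B_\k$ of the extension of $\phi$ with periodic increments. Likewise, $a'\mapsto a'-a$ is a diffeomorphism at fixed $\ti\phi$.

Let $D=\p a'/\p a$ at fixed $\phi$, and let $\ti D=\p a/\p a'$ at fixed $\ti\phi$. Then $D$ is the monodromy of $\d_x=(S-1)R\d$ on $\fh$. By \eqref{back}, $\ti D^{-1}$ is the monodromy of $\d_x=(1-S^{-1})R\d$ on $\fh$. So the transpose of $\ti D$ is the monodromy of $\xi_x=R(S-1)\xi$ on $\R^n/\R(1,\ldots,1)$, and $S-1$ conjugates it to $D$. Thus $\det(1-D)=\det(1-\ti D)$.

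Let $G\geq0$ be bounded and continuous, and let $\vartheta_\e$ be an approximate identity on $\fh$. By Step 1,
\begin{multline*}
\iint\vartheta_\e(a'-a)\,|\det(1-D)|\,G(\ti\phi)\rd a\rd\mathcal W(\phi)\\
=\iint\vartheta_\e(a'-a)\,|\det(1-\ti D)|\,\frac{\nu(a')}{\nu(a)}\,G(\ti\phi)\rd a'\rd\mathcal W(\ti\phi).
\end{multline*}
Use $a'-a$ as the variable of integration on both sides, and let $\e\to0$. Dominated convergence on the left and Fatou's lemma on the right give $\int G\circ B_\k\rd\mathcal W\geq\int G\rd\mathcal W$. Applying this also to $\sup G-G$ gives equality.

Finally, $B_\k$ is continuous and preserves $\phi(1)-\phi(0)$. So it preserves the Brownian bridge with almost every value of this difference. By continuity it preserves the bridge with every value, in particular with the value $0$.
\end{proof}

\begin{cor}\label{loc}
Let $I=\R$ or $S^1$. Then $|\eta(x)|$ is at most a constant times one plus the oscillation of $\phi$ on $[x-1,x]$. As $\k\to\infty$, $\eta(x)=O(\k^{-1/2})$. If $x-x_0\geq\frac14$, then $\eta(x)$ differs by $O(\k^{-m})$, for every $m$, from the solution of \eqref{sde} that vanishes at $x_0$.
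\end{cor}

\begin{proof}
The first and last statements follow from Lemma \ref{con}, because the oscillation of $\phi$ on a bounded interval has Gaussian tails. The second holds on $\R$ because $\eta(x)$ has law $\nu$. The last statement transfers it to $S^1$.
\end{proof}

\section{B\"acklund transformations with large parameter}\label{s4}

In this section, we show that a BT with large parameter, followed by a translation, is a short backward step of the flow.

An {\it observable\/} is a function $\ell$ on $X$ of the form below. Its {\it velocity\/} $g$ is its time derivative according to \eqref{wk} or \eqref{dym}:
\begin{align*}
&\ell=\log\li w_i,f\ri, && g=-\frac{\li J_i,f'\ri}{\li w_i,f\ri} && (n\geq3),\\
&\ell=\oint fw^{-2}\rd y, && g=\frac12\oint f'''w\rd y && (n=2).
\end{align*}
In the first line $f\in C_c^\infty(\R)$ is nonnegative and not identically zero. In the second line $f\in C^\infty(S^1)$. Observables are continuous, and countably many of them separate the points of $X$. Velocities are functions on $\Omega$ and belong to every $L^p(\mu)$. Let $(\tau_a\phi)(x)=\phi(x+a)$.

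\begin{thm}\label{exp}
There is a constant $c=c(n)$ with the following property. Let $T_\k=\tau_aB_\k$, where
\begin{align*}
&a=\k^{-1}+c\s^2\k^{-2}, && h=\tfrac12\k^{-2} && (n\geq3),\\
&a=\textstyle\oint s_1\rd x, && h=\tfrac13\k^{-3} && (n=2).
\end{align*}
Then the maps $T_\k$ commute with each other and preserve $\mu$. For every observable and every $p<\infty$,
$$g_\k:=\frac{\ell-\ell\circ T_\k}{h}\longrightarrow g\quad\text{in }L^p(\mu)\text{ as }\k\to\infty .$$
\end{thm}

\begin{proof}[Proof for $n\geq3$]
The first two statements follow from Theorems \ref{perm} and \ref{inv}. Fix $i$. We first take $I=\R$, so that $\eta$ is adapted.

The linear part of $b^+$ is $S-1$, whose eigenvalues on $\fh$ have negative real parts. So the corresponding derivation is invertible on linear forms and on quadratic forms. Hence there is a polynomial $G$ of degree two on $\fh$, with $G(0)=0$, such that
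$$|\nabla G\cdot b^+-(e^{-\eta_i}-1)|\leq C|\eta|^3e^{C|\eta|}.$$
Its linear part is $-((S-1)^{-1}\eta)_i$, so $\nabla G(0)\cdot\rd\a=-\rd\phi_i$. By It\^o's formula and Corollary \ref{loc},
\begin{align*}
\rd\big(w_iG(\eta)\big)={}&\k w_i(e^{-\eta_i}-1)\rd x-w_i\rd\phi_i+c_0\s^2w_i\rd x\\
&+O(\k^{-1/2})\rd x+O(\k^{-1/2})\cdot\rd\a .
\end{align*}
Here $c_0$ is a constant, and by cyclic symmetry it does not depend on $i$. Integrate against $f'$. The left side contributes $-\li w_iG(\eta),f''\ri=O(\k^{-1/2})$. Therefore
\beq\label{key}
\k\li w_i(e^{-\eta_i}-1),f'\ri=\int f'w_i\rd\phi_i-c_0\s^2\li w_i,f'\ri+O(\k^{-1/2}).
\eeq
This also holds for $I=S^1$. Indeed, by a partition of unity we may assume that $f$ is supported in $[x_0+\frac14,x_0+\frac12]$. By Corollary \ref{loc}, we may then replace $\eta$, for either choice of $I$, by the solution that vanishes at $x_0$. After this replacement \eqref{key} is a local estimate.

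By \eqref{bt}, $\li\ti w_i,f\ri=\li w_i,f\ri+\k^{-1}\li w_ie^{-\eta_i},f'\ri$ for every test function $f$. Also
$$\li\tau_a\ti w_i,f\ri=\li\ti w_i,f-af'+\tfrac12a^2f''\ri+O(\k^{-3}).$$
Together with \eqref{key}, these give
$$\k^2\li\tau_a\ti w_i-w_i,f\ri=\int f'w_i\rd\phi_i-\tfrac12\li w_i,f''\ri-(c_0+c)\s^2\li w_i,f'\ri+O(\k^{-1/2}).$$
By It\^o's formula, $-\li w_i,f''\ri=\int f'w_i\rd\a_i+\s^2\li w_i,f'\ri$. Since $\phi_i+\frac12\a_i=\frac12\b_i$, the choice $c=\frac12-c_0$ makes the right side equal to $\frac12\li J_i,f'\ri+O(\k^{-1/2})$. Finally, $\li w_i,f\ri$, $\li\tau_a\ti w_i,f\ri$ and their reciprocals have bounded moments, so we may pass to logarithms.
\end{proof}

\begin{proof}[Proof for $n=2$]
Write $s=s_1$. By \eqref{bt}, $\ti y=y-s$ is a primitive of $\ti w$. The translation $\tau_a$ restores the normalization of this primitive. So $T_\k$ sends the function $w$ of $y$ to the function $\ti w$ of $\ti y$. By \eqref{pm}, the maps $T_\k$ commute.

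The map $T_\k$ commutes with translations, and it agrees with $B_\k$ modulo translations. A translation invariant measure on $\Omega$ is determined by its image in $\Omega/S^1$. So $T_\k$ preserves $\mu$.

Since $s_1s_2=\k^{-2}$, \eqref{bt} gives $w\ti w=\k^2s^2$. Therefore
\beq\label{ll}
\ell=\oint\frac{f(y)\rd\ti y}{\k^2s^2},\qquad \ell\circ T_\k=\oint\frac{f(\ti y)\rd y}{\k^2s^2}.
\eeq
Put $m=\frac12(y+\ti y)$. Taylor's formula at $m$ gives
$$\frac{f(\ti y)\rd y-f(y)\rd\ti y}{s^2}=-\rd\Big(\frac{f(m)}s\Big)-\frac{sf'''(m)}{24}\rd m+\frac{f''(m)}8\rd s,$$
with an error bounded by $C(s^3\rd m+s^2|\rd s|)$. We have $s=we^{-\eta_1}/\k$, $\rd m=\frac12(w+\ti w)\rd x$ and $\rd s=(w-\ti w)\rd x$. Integrating the last term by parts, we obtain
$$\ell\circ T_\k-\ell=-\frac1{6\k^2}\oint sf'''(m)\rd m+O(\k^{-4}).$$
By Corollary \ref{loc}, $\k\oint sf'''(m)\rd m\to\oint f'''(y)w^2\rd x=2g$ in every $L^p(\mu)$.
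\end{proof}

\section{The Cauchy problem}\label{s5}

In this section, we
\begin{enumerate}
\item[(i)] construct $\Phi_t$,
\item[(ii)] show that BTs map regular solutions to regular solutions,
\item[(iii)] deduce uniqueness.
\end{enumerate}

Given Definition \ref{reg}(i), condition (ii) is equivalent to
\beq\label{int}
\ell(\phi(t))-\ell(\phi(s))=\int_s^tg(\phi(\tau))\rd\tau\quad\text{for all observables.}
\eeq
There is also a time reversal $\iota$, given by $(\iota\phi)_i=-\phi_{-i}$ for $n\geq3$ and by $(\iota w)(y)=w(-y)$ for $n=2$. It preserves $\mu$. If $\phi(t)$ is a regular solution, then so is $\iota\phi(-t)$.

\begin{lem}\label{kol}
Let $\phi(t)$ be a process that satisfies Definition \ref{reg}(i). Suppose that, for each $p<\infty$, the $L^p$ norm of $\ell(\phi(t))-\ell(\phi(s))$ is at most $C_p|t-s|\,\|g\|_p$ for all observables. Then $\phi$ has a continuous version. For $n\geq3$, it has the H\"older regularity stated in Theorem \ref{main}(a).
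\end{lem}

\begin{proof}
Let $f$ be a bump function of width $\d$ and integral $1$. For $n\geq3$, center it at $x$. Then $\ell-\a_i(x)=O(\d^{1/2})$ and $g=O(\d^{-3/2})$. The choice $\d=|t-s|^{1/2}$ bounds $\a_i(x,t)-\a_i(x,s)$ by $C|t-s|^{1/4}$ in $L^p$.

For $n=2$, center $f$ at $y$. Then $\ell-w(y)^{-2}=O(\d^{1/3})$ and $g=O(\d^{-3})$. This bounds the time increments of $w^{-2}$, and hence those of $\log w$, by $C|t-s|^{1/10}$ in $L^p$. In both cases Kolmogorov's criterion applies in the two variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a) and (c)]
For $t\geq0$, let
$$\calP^\k_tF=\sum_{k\geq0}e^{-t/h}\frac{(t/h)^k}{k!}\,F\circ T_\k^k .$$
This operator is a contraction on $L^1(\mu)$. Differences $\ell\circ T_\k^j-\ell\circ T_\k^k$ are functions on $\Omega$, and they satisfy
\beq\label{lip}
\|\ell\circ T_\k^j-\ell\circ T_\k^k\|_p\leq|j-k|\,h\,\|g_\k\|_p .
\eeq
So $\calP^\k_t\ell$ is defined, and $\frac{\rd}{\rd t}\calP^\k_t\ell=-\calP^\k_tg_\k$. The variance of the Poisson distribution gives
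\beq\label{cher}
\|\calP^\k_t\ell-\ell\circ T_\k^{\lfloor t/h\rfloor}\|_1\leq(\sqrt{th}+h)\|g_\k\|_1 .
\eeq
Since the maps $T_\k$ commute,
$$\frac{\rd}{\rd s}\calP^\k_s\calP^{\bar\k}_{t-s}\ell=\calP^\k_s\calP^{\bar\k}_{t-s}(g_{\bar\k}-g_\k).$$
Hence $\|\calP^\k_t\ell-\calP^{\bar\k}_t\ell\|_1\leq t\|g_\k-g_{\bar\k}\|_1$.

Let $\phi$ have law $\mu$, and put $\phi_\k(t)=T_\k^{\lfloor t/h\rfloor}\phi$. By Theorem \ref{exp}, $\ell(\phi_\k(t))-\ell(\phi)$ converges in $L^1$ for every observable. Each $\phi_\k(t)$ has law $\mu$. For $n\geq3$, the constant in $\phi_\k(t)$ is controlled by one observable for each $i$. So the family $\phi_\k(t)$ is tight in $X$.

Observables are continuous and separate points. Hence every weak limit of the pairs $(\phi_\k(t),\phi_{\bar\k}(t))$ is carried by the diagonal. It follows that $\phi_\k(t)$ converges in probability. We call the limit $\Phi_{-t}\phi$. It has law $\mu$, and by \eqref{lip} and Lemma \ref{kol} we may take it to be continuous in $t$.

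Telescoping gives
$$\ell(\phi_\k(t))-\ell(\phi)=-\int_0^{h\lfloor t/h\rfloor}g_\k(\phi_\k(s))\rd s .$$
All the variables $\phi_\k(s)$ and $\Phi_{-s}\phi$ have law $\mu$. Approximating $g$ in $L^1(\mu)$ by bounded continuous functions, we see that $g_\k(\phi_\k(s))\to g(\Phi_{-s}\phi)$ in $L^1$. So \eqref{int} holds for nonpositive times. For $t>0$, we set $\Phi_t=\iota\Phi_{-t}\iota$.
\end{proof}

\begin{thm}\label{btreg} {\rm [BT for regular solutions]}
If $\phi(t)$ is a regular solution, then $T_\k\phi(t)$ has a version that is a regular solution, with the same constant in Definition \ref{reg}(i).
\end{thm}

Condition (i) is preserved because $T_\k$ preserves $\mu$. By Lemma \ref{kol}, it is enough to verify the equation almost surely for each pair of times. In the proofs below $\k$ is fixed, and constants may depend on it.

\begin{proof}[Proof for $n\geq3$]
Translations preserve regular solutions, so we consider $B_\k$. We regard a periodic $\phi$ as a function on $\R$. Let $\ti J$ be the current of $\ti\phi$. By \eqref{bt},
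\beq\label{jt}
\ti J_i=\frac{s_i}{s_{i+1}}\big(J_{i+1}+w_{i+1}(r_{i+2}-r_i)\big).
\eeq
Indeed, $s_i/s_{i+1}$ is $C^1$ in $x$, so summation by parts gives this identity for the limits of the Riemann sums. Since $\ti w_i=w_i-(s_i)_x$, it suffices to prove that $(s_i)_t=J_i-\ti J_i$ in the sense of distributions.

Mollify in $x$. Then $w^\e$ is absolutely continuous in $t$, and $(w_i^\e)_t=(J_i^\e)_x$. Let $l$ be a large integer. Let $\psi$ solve \eqref{lin} for the weights $w^\e$ on $[-l,\infty)$, with $\psi_1=1$ and $\eta_1=\cdots=\eta_{n-1}=0$ at $x=-l$. Until the last paragraph of the proof, $s,r,U,V$ refer to these mollified data.

Set $\xi_i=(\psi_t-V\psi)_i/\psi_i$. Then
\begin{align}
(s_i)_t&=J^\e_i-\frac{s_i}{s_{i+1}}\big(J^\e_{i+1}+w^\e_{i+1}(r_{i+2}-r_i)\big)+s_i(\xi_i-\xi_{i+1}),\label{st}\\
(\xi_i)_x&=r_i(\xi_{i+1}-\xi_i)-\frac{E^{(\e)}_i}{s_is_{i+1}} .\label{xi}
\end{align}
The first identity follows from the definition of $\xi$, and the second from \eqref{zc}. After substituting $(w_i^\e)_t=(J_i^\e)_x$, the value of $\xi$ at time $t$ is a function of the class of $\phi(t)$ in $\Omega$. We estimate this function under $\mu$.

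On $[k,k+1]$ the weights $w^\e$ are $M_k$-regular for all $\e\leq1$, where the $M_k$ are local oscillations of $\phi$ and have uniformly Gaussian tails. So for $x$ in a fixed compact set, the factor $\Theta(x,k)$ of Lemma \ref{con} is $O((1+|k|)^{-2})$, uniformly in $\e$. Also, $\xi(-l)$ has moments bounded by constants $C_\e$ that do not depend on $l$.

Solve \eqref{xi} by variation of constants, and split the integral into unit intervals. On $[k,k+1]$, integrate by parts against the primitive of $E_i^{(\e)}$. By Lemma \ref{con}(i), the $C^1$ norms of $P(k+1,\cdot)$ and of $(w_iw_{i+1})(k)/(s_is_{i+1})$ are at most $Ce^{CM_k}$. So the contribution of this interval to $\xi(k+1)$ is at most
$$Ce^{CM_k}\max_i\frac{1}{(w_iw_{i+1})(k)}\sup_{k\leq z\leq k+1}\Big|\int_k^zE_i^{(\e)}\Big| .$$
By Lemma \ref{comm} and stationarity, this tends to $0$ in every $L^p(\mu)$ as $\e\to0$, uniformly in $k$ and $l$. The last, incomplete interval is treated in the same way. Multiplying by the factors $\Theta$ and summing, we get
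$$\|\osc\xi(x)\|_p\leq C_\e l^{-2}+o(1)\qquad(\e\to0).$$

Let $l\to\infty$ and then $\e\to0$. By Lemma \ref{con} and continuous dependence on the weights, the ratios $s$ converge to the ratios of $\phi$ locally in $C^1$, with bounded moments. The primitives of $J^\e$ converge locally uniformly, in every $L^p(\mu)$. So the right side of \eqref{st}, tested against a smooth function of $x$ and divided by $w_i(0,t)$, converges in $L^1(\mu)$. The factor $w_i(0,t)$ is continuous in $t$. By Definition \ref{reg}(i), we may therefore pass to the limit in probability in the time integral of \eqref{st}. By \eqref{jt}, the limit is $(s_i)_t=J_i-\ti J_i$.
\end{proof}

\begin{proof}[Proof for $n=2$]
We use $y$ as the space variable, and put $\rho=w^{-2}$. By \eqref{bt}, $Z=1/s_1$ is the positive periodic solution of
\beq\label{ric}
Z_y=\k^2\rho-Z^2 .
\eeq
In what follows, $f$ and its derivatives are evaluated at $\ti y=y-1/Z$. By \eqref{ll} and $w\ti w=\k^2s_1^2$,
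\beq\label{tg}
\ell\circ T_\k=\k^{-2}\oint fZ^2\rd y,\qquad g\circ T_\k=\frac{\k^4}2\oint f'''w^{-3}Z^{-4}\rd y .
\eeq

Mollify in $y$, and write $\varrho=\rho^\e$ and $b=w^\e$. Then $\varrho_t=-\frac12b_{yyy}$. On a bounded time interval, $w$ and $1/w$ are bounded almost surely; we let constants depend on these bounds. Let $\Lambda(t)$ be the H\"older norm of order $\frac25$ of $w(\cdot,t)$. By Definition \ref{reg}(i), $\Lambda^3$ is almost surely integrable in $t$.

The defect $\d=\varrho b^2-1$ is quadratic in the oscillation of $w$ at scale $\e$. So
$$|\d|\leq C\e^{4/5}\Lambda^2,\qquad |b_y|\leq C\e^{-3/5}\Lambda .$$
We write $\approx$ for equality up to an error at most $C\e^{1/5}\Lambda^3$. In particular, $\varrho b\approx1/b$ and $\varrho b_y\approx-(1/b)_y$.

Now let $Z$ solve \eqref{ric} with $\varrho$ in place of $\rho$. It is bounded above and below uniformly in $\e$. It depends smoothly on $\varrho$, because $\p_y+2Z$ is invertible on the circle. Differentiating \eqref{ric} gives
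$$(\p_y+2Z)\Big(Z_t-\k^2\big((bZ)_y-\tfrac12b_{yy}\big)\Big)=-\k^4(2\varrho b_y+\varrho_yb)=-\k^4\Big(\Big(\frac\d b\Big)_y+\frac{\d b_y}{b^2}\Big).$$
Hence $Z_t\approx\k^2((bZ)_y-\frac12b_{yy})$.

Put $F=f'+2Zf$ and $H=f''Z^{-2}+2f'Z^{-1}+2f$. Since $\ti y_y=\k^2\varrho Z^{-2}$, we have
\begin{gather*}
F_y=\k^2\varrho H-2fZ^2,\qquad H_y=\k^2\varrho f'''Z^{-4}+2f''Z^{-1}+2f',\\
(fZ^2)_y=\k^2\varrho F-2fZ^3 .
\end{gather*}
Therefore
\begin{align*}
\frac{\rd}{\rd t}\,\k^{-2}\oint fZ^2\rd y&=\k^{-2}\oint FZ_t\rd y\approx\oint F_y\big(\tfrac12b_y-bZ\big)\rd y\\
&\approx\oint\Big(\frac{\k^2H_y}{2b}+b(fZ^2)_y-\frac{\k^2ZH}b+2bfZ^3\Big)\rd y\\
&\approx\frac{\k^4}2\oint f'''b^{-3}Z^{-4}\rd y .
\end{align*}
Integrate in $t$ and let $\e\to0$. By \eqref{tg}, we obtain \eqref{int} for $T_\k\phi(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
By translation and reversal of time, it suffices to prove that $\phi(-t)=\Phi_{-t}\phi(0)$ for $t>0$. By Theorem \ref{btreg}, each $T_\k^k\phi$ is a regular solution with the same constant $C$. Hence
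$$\frac{\rd}{\rd s}\,(\calP^\k_{t-s}\ell)(\phi(-s))=\big(\calP^\k_{t-s}(g_\k-g)\big)(\phi(-s)),$$
where termwise differentiation is justified by \eqref{lip}. It follows that
$$\mathbb E\,\big|\ell(\phi(-t))-(\calP^\k_t\ell)(\phi(0))\big|\leq Ct\,\|g_\k-g\|_1\longrightarrow0 .$$
By \eqref{cher} and part (c), $(\calP^\k_t\ell)(\phi(0))\to\ell(\Phi_{-t}\phi(0))$ in probability. Since observables separate points, the claim follows. The group law is the special case in which $\phi(t)$ is the solution of part (a).
\end{proof}

\section{Approximation by classical solutions}\label{s6}

In this section, we prove Theorem \ref{app}. In both cases we show that every limit is a regular solution, and then apply uniqueness. We need one estimate.

\begin{lem}\label{hi}
Let $I=S^1$ and $n\geq3$. Let $\a$ denote $P_N\a_i$, normalized to have mean zero, and let $f\in C^2(S^1)$. Then for $2\leq p<\infty$,
$$\|(1-P_N)(fe^\a)\|_{L^p(\mu\times S^1)}\leq C_pN^{-9/16}\|f\|_{C^2}.$$
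\end{lem}

\begin{proof}
The projections $P_N$ are uniformly bounded on $L^p(S^1)$. All norms below are taken in $L^p(\mu\times S^1)$, with $\|f\|_{C^2}=1$ and $N$ large. Let $N_1=\lfloor N^{3/4}\rfloor$ and $N_2=\lfloor N^{7/8}\rfloor$. Set $G=fe^{P_{N_1}\a}$ and $\theta=\a-P_{N_1}\a$.

Since $\theta=O(N_1^{-1/2})$, we have $fe^\a=G(1+\theta)+O(N^{-3/4})$. Since $G_{xx}=O(N_1^{3/2})$, we have
$$(1-P_{N_2})G=O(N_2^{-2}N_1^{3/2})=O(N^{-5/8}).$$
Finally,
$$(1-P_N)\big((P_{N_2}G)(1+\theta)\big)=(1-P_N)\big((P_{N_2}G)(1-P_{N-N_2})\a\big),$$
and $(1-P_{N-N_2})\a=O(N_2^{1/2}N^{-1})=O(N^{-9/16})$. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{app}(a)]
The matrix $K$ is skew-symmetric. So \eqref{gal} induces a finite dimensional Hamiltonian system for $\phi^N_x$, with Hamiltonian $\oint(\frac12v\cdot Kv_x+\frac13\sum v_i^3)\rd x$, and this system conserves $\oint|v|^2\rd x$. Hence its solutions are global. By Liouville's theorem, the class of $\phi^N(t)$ in $\Omega$ has the same law as that of $P_N\phi$.

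Let $\a,\b,w$ denote the quantities $\a_i,\b_i,w_i$ of $\phi^N$, and periodize the test function $f$. Then \eqref{gal} gives
$$\frac{\rd}{\rd t}\li w,f\ri=-\oint f'w\b_x\rd x-\oint\big((1-P_N)(fw)\big)\a_x\b_x\rd x .$$
So $\frac{\rd}{\rd t}\ell(\phi^N)=g^N(\phi^N)$ for a function $g^N$ on $\Omega$.

Evaluate this function at $P_N\phi$, where $\phi$ has law $\mu$. Since $\b$ is independent of $\a$, both integrals are Gaussian conditionally on $\a$. The first converges in every $L^p(\mu)$ to $\li J_i,f'\ri$, because $P_N(f'w)\to f'e^{\a_i}$ in $L^2(S^1)$ with bounded moments. The second is $O(N^{-1/16}\|f\|_{C^2})$, by Lemma \ref{hi} and the bound $\a_x=O(N^{1/2})$. Thus $g^N\circ P_N\to g$ in every $L^p(\mu)$.

For a bump function of width $\d$, the norms of $g^N\circ P_N$ are bounded by a fixed power of $1/\d$, uniformly in $N$. So the proof of Lemma \ref{kol} shows that the processes $\phi^N$ are tight in $C(\R,X)$. Every weak limit has law $\mu$ at each time.

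If $G$ is bounded and continuous on $\Omega$, then $\|(g^N-G)\circ P_N\|_1\to\|g-G\|_1$. The right side can be made arbitrarily small. So every weak limit satisfies \eqref{int}, and is therefore a regular solution. By Theorem \ref{main}(b), the pair $(\phi,\phi^N)$ converges in law to $(\phi,\Phi_\cdot\,\phi)$. Since the second component of the limit is a measurable function of the first, the convergence holds in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{app}(b)]
The mKdV flow on $L^2(S^1)$ is the continuous extension of the flow on smooth data \cite{KT}. So the corresponding solutions of \eqref{mkdv} satisfy \eqref{int}. The flow of \eqref{mkdv} commutes with translations, and it agrees with the mKdV flow modulo translations. Hence it preserves $\mu_k$.

By hypothesis, the H\"older norms of order $\frac13$ of $w$ and of $1/w$ have moments bounded uniformly in $k$. So the proof of Lemma \ref{kol} shows that the solutions are tight in $C(\R,X)$. For $n=2$, both $\ell$ and $g$ are continuous on $X$. Hence every weak limit satisfies \eqref{int} and has law $\mu$ at each time. By Theorem \ref{main}(b), it is the regular solution with initial law $\mu$.
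\end{proof}

\end{document}
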